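\documentclass[11pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{lmodern}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\renewcommand{\theenumi}{\alph{enumi}}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}

\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{definition}[equation]{Definition}
\newtheorem{notation}[equation]{Notation}
\newtheorem{discussion}[equation]{Discussion}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\bd}{\mathbf{d}}
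\newcommand{\bS}{\mathbf{S}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\frakm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\define}[1]{\textbf{#1}}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\homology}{H}

\begin{document}

\title{The cone of Betti tables over a ring of minimal multiplicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the cone of Betti tables of all finitely generated graded modules over a standard graded Cohen--Macaulay ring of minimal multiplicity, in every dimension and over every field. This includes all quadric hypersurfaces and all varieties of minimal degree.
\end{abstract}

\maketitle

\section{Introduction}

Boij and S\"oderberg \cite{BS1} proposed studying Betti tables over a polynomial ring through the rational cone that they generate (Definition~\ref{def:cone}). Pure resolutions were constructed in characteristic zero by Eisenbud, Fl\o ystad and Weyman \cite{EFW}. The conjectures of \cite{BS1} were proved by Eisenbud and Schreyer \cite{ES}, and extended to arbitrary modules in \cite{BS2}. The extremal rays of the cone come from Cohen--Macaulay modules with pure resolutions, one ray for each degree sequence, and every Betti table decomposes uniquely along a chain of these rays.

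Over other Cohen--Macaulay rings, modules of finite projective dimension behave in the same way \cite{EE,IMW}, but infinite resolutions are much less well understood. The whole cone is known for quadrics in two variables \cite{BBEG}, for three non-collinear points \cite{GS}, and more generally for Cohen--Macaulay rings of minimal multiplicity and dimension at most one \cite{AK}. Kummini and Sam \cite{KS} found the cones of Cohen--Macaulay modules over a rational normal curve, and asked for the cone of all modules. Erman and Sam \cite[\S3]{ErS} proposed quadric hypersurfaces and the Veronese surface as the next cases. In higher dimension, Sam and VandeBogert \cite{SV} constructed pure resolutions over quadrics of odd rank in characteristic zero. Ananthnarayan, Javadekar and Kumar \cite{AJK} described the cone of maximal Cohen--Macaulay modules over rings of minimal multiplicity; their paper also surveys the known cases.

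In this paper we treat all Cohen--Macaulay rings of minimal multiplicity. Among them are the quadrics of every rank, the rational normal scrolls and the Veronese surface; most have infinite Cohen--Macaulay representation type. Our main result is Theorem~\ref{thm:main}, which gives the extremal rays of the whole cone, a unique decomposition along chains, and explicit defining inequalities. In dimension $n$, the rays are those of the polynomial ring in $n$ variables, together with one infinite pure resolution of degree sequence $(d_0,\dots,d_n,d_n+1,d_n+2,\dots)$ for each $d_0<\dots<d_n$. Corollary~\ref{cor:depth} allows conditions on codimension and depth, and contains the main theorem of \cite{KS}. Theorem~\ref{thm:converse} shows that the class of rings cannot be enlarged: apart from $\Bbbk[x]/(x^m)$, no other singular standard graded algebra has a cone generated by Cohen--Macaulay modules with pure resolutions, one for each degree sequence. We work out an example on the Veronese surface in \S\ref{sec:example}.

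The complexes of \cite{EFW} give pure resolutions over $\Bbbk[x_1,\dots,x_n,y]/(y^2)$ in characteristic zero, as pointed out in \cite[\S3]{ErS}. We obtain them in every characteristic by using Hecke algebras in place of symmetric groups. We then carry them to an arbitrary ring of minimal multiplicity by letting $y$ act as the differential of the resolution of the residue field. (A different functor is used to transport the complexes of \cite{EFW} to quadrics in \cite{SV}.) The same construction, applied to the Koszul dual algebra, gives linear complexes that replace the supernatural bundles of \cite{ES}. Our inequalities, and the proof that they hold, are modelled on the pairing of \cite{ES,EE}.

\section{Preliminaries}

Throughout, $\Bbbk$ is a field, and modules over graded rings are finitely generated and graded unless we say otherwise.

\begin{definition}\label{def:cone}
Let $R$ be a standard graded $\Bbbk$-algebra with homogeneous maximal ideal $\frakm$. The \define{Betti table} $\beta(M)$ of an $R$-module $M$ is the element of $\VV=\prod_{i\ge0}\bigoplus_{j\in\ZZ}\QQ$ with entries $\beta_{i,j}(M)=\dim_\Bbbk\Tor_i^R(M,\Bbbk)_j$. The \define{cone of Betti tables} $\BB(R)$ consists of the finite nonnegative rational combinations of these. A nonzero module has a \define{pure resolution} if each $\Tor_i^R(M,\Bbbk)$ lives in at most one degree; the degrees that occur form its \define{degree sequence}.
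\end{definition}

Except in Theorem~\ref{thm:converse}, $R$ is a standard graded Cohen--Macaulay $\Bbbk$-algebra of dimension $n\ge 0$ and of \define{minimal multiplicity} $e\ge2$. This means that its Hilbert series is
\[
H_R(t)=\sum_m h(m)t^m=\frac{1+(e-1)t}{(1-t)^n}.
\]
If $\Bbbk$ is infinite, we fix a regular sequence of linear forms $x_1,\dots,x_n$ and put $\overline R=R/(x_1,\dots,x_n)$. Then $\frakm^2\overline R=0$ and $\dim \overline R_1=e-1$. The $i$th term of the minimal resolution of $\Bbbk$ over $\overline R$ is $\overline R(-i)^{(e-1)^i}$. Thus $\overline R$ is Koszul, and hence so is $R$ \cite[Chapter~2]{PP}.

Let $\WW\subset\VV$ be the subspace defined by $\beta_{i+1,j+1}=(e-1)\beta_{i,j}$ for all $i\ge n+1$ and all $j$. The \define{reduced table} $\bar\beta$ of $\beta\in\WW$ has columns $0,\dots,n$, the last of which is indexed by $\frac12\ZZ$. For $j\in\ZZ$ its entries are
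\[
\bar\beta_{i,j}=\beta_{i,j}\quad(i<n),\qquad
\bar\beta_{n,j-\frac12}=\frac{\beta_{n+1,j+1}}{e-1},\qquad
\bar\beta_{n,j}=\beta_{n,j}-\frac{\beta_{n+1,j+1}}{e-1}.
\]
It has finite support, and it determines $\beta$ through
\begin{equation}\label{eq:unreduce}
\beta_{n,j}=\bar\beta_{n,j-\frac12}+\bar\beta_{n,j},\qquad
\beta_{n+k,j+k}=(e-1)^k\bar\beta_{n,j-\frac12}\quad(k\ge1).
\end{equation}

\begin{lemma}\label{lem:tail}
For every $R$-module $M$, we have $\beta(M)\in\WW$ and $\bar\beta(M)\ge0$.
\end{lemma}

\begin{proof}
We may extend $\Bbbk$ to an infinite field. Let $F_\bullet$ be the minimal resolution of $M$. The $n$th syzygy of $M$ is zero or maximal Cohen--Macaulay, so $F_{\ge n}\otimes\overline R$ is a minimal resolution over $\overline R$. The image of $F_{n+1}\otimes\overline R$ lies in $\frakm(F_n\otimes\overline R)$, so it is killed by $\frakm$ and equals $\bigoplus_j\Bbbk(-j)^{\beta_{n+1,j}(M)}$. The resolution of $\Bbbk$ over $\overline R$ now shows that $\beta(M)\in\WW$. The same inclusion in degree $j+1$ gives $\beta_{n+1,j+1}(M)\le(e-1)\beta_{n,j}(M)$.
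\end{proof}

\begin{lemma}\label{lem:field}
Let $K/\Bbbk$ be a field extension and $N$ a module over $R\otimes K$. There is an $R$-module with the same dimension and depth as $N$ whose Betti table is a positive multiple of $\beta(N)$. In particular, $\BB(R)=\BB(R\otimes K)$.
\end{lemma}

\begin{proof}
The part $F_{n+2}\to\dots\to F_0$ of the minimal resolution of $N$ is defined over $R\otimes D$ for a finitely generated $\Bbbk$-subalgebra $D\subset K$. Let $N_D$ be the cokernel of $F_1\to F_0$ over $R\otimes D$. By generic freeness, after inverting an element of $D$ we may assume that this complex is exact at $F_1,\dots,F_{n+1}$, and that $N_D$ and its Koszul homology on a basis of $R_1$ are free over $D$. Let $\Bbbk'$ be the quotient of $D$ by a maximal ideal. The $(R\otimes\Bbbk')$-module $N_D\otimes_D\Bbbk'$ has the same dimension and depth as $N$, and the same $\beta_{i,j}$ for $i\le n+1$. By Lemma~\ref{lem:tail} it has the same Betti table. Viewing it as an $R$-module multiplies this table by $[\Bbbk':\Bbbk]<\infty$. The last assertion follows because extension of scalars preserves Betti tables.
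\end{proof}

By Lemma~\ref{lem:field} we may replace $\Bbbk$ by $\Bbbk(q)$ in all of our proofs about $R$. So we assume that \emph{$\Bbbk$ contains an element $q\neq0$ that is not a root of unity}.

\begin{discussion}[Hecke algebras]\label{disc:hecke}
The Hecke algebra $\cH_m$ has generators $T_1,\dots,T_{m-1}$, subject to the braid relations and $(T_i-q)(T_i+1)=0$. We use the following facts, which hold in every characteristic for our $q$ \cite[Chapter~3]{Mat}. The algebra $\cH_m$ is split semisimple, with simple modules $V_\nu$ indexed by the partitions of $m$. The module $V_\nu$ has a \emph{seminormal basis} $v_{\mathsf t}$, indexed by the standard tableaux of shape $\nu$, with these properties.
\begin{enumerate}
\item If $i$ and $i+1$ lie in one row of $\mathsf t$, then $T_iv_{\mathsf t}=qv_{\mathsf t}$. If they lie in one column, then $T_iv_{\mathsf t}=-v_{\mathsf t}$.
\item Otherwise, let $\mathsf t'$ be obtained by exchanging $i$ and $i+1$. Then $T_iv_{\mathsf t}=av_{\mathsf t}+bv_{\mathsf t'}$, where $b\neq0$, and $a,b$ depend only on the boxes containing $i$ and $i+1$.
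\end{enumerate}
We write $\one_m=V_{(m)}$. For an $\cH_l$-module $X$ and an $\cH_m$-module $Y$, we write $X\circ Y$ for the $\cH_{l+m}$-module $\Ind(X\boxtimes Y)$.

Let $\lambda$ be a partition of $l$. By (a) and (b), the $\cH_l$-linear maps $V_\lambda\to V_\nu$ are the maps
\begin{equation}\label{eq:cu}
v_{\mathsf s}\mapsto\sum_{\mathsf u}c_{\mathsf u}v_{\mathsf s\cup\mathsf u},\qquad c_{\mathsf u}\in\Bbbk,
\end{equation}
where $\mathsf u$ runs over the standard fillings of $\nu/\lambda$ by $l+1,\dots,|\nu|$. (There are none if $\lambda\not\subseteq\nu$.) By Frobenius reciprocity, maps $V_\lambda\circ\one_{|\nu|-l}\to V_\nu$ correspond to those maps \eqref{eq:cu} on whose image every $T_i$ with $i>l$ acts by $q$. Consider such a map. If $\mathsf u$ and $\mathsf u'$ differ by exchanging $i$ and $i+1$, then by (b) each of $c_{\mathsf u},c_{\mathsf u'}$ determines the other, and they vanish together. Any two standard fillings are connected by such exchanges. Hence these maps form a space of dimension at most one, and
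\begin{equation}\label{eq:allnonzero}
\text{for a nonzero such map, every $c_{\mathsf u}$ is nonzero.}
\end{equation}
If $\nu/\lambda$ has two boxes in one column, then some $\mathsf u$ has consecutive entries in one column, and $c_{\mathsf u}=0$ by (a). Comparing dimensions with the classical Pieri rule, we obtain
\begin{equation}\label{eq:pieri}
V_\lambda\circ\one_a\cong\bigoplus_{\nu}V_\nu,
\end{equation}
where $\nu/\lambda$ runs over the horizontal strips with $a$ boxes.
\end{discussion}

\begin{discussion}[Schur modules]\label{disc:schur}
Fix $I\subseteq\{1,\dots,\ell\}$ and scalars $q_{ab}\in\Bbbk^\times$. Let $Q$ be the algebra with generators $u_1,\dots,u_\ell$ and relations
\[
u_bu_a=q_{ab}u_au_b\quad(a<b),\qquad u_a^2=0\quad(a\in I).
\]
It is $\ZZ^\ell$-graded. We call the total degree the \define{degree}, and the degree in $u_\ell$ the \define{weight}. The category of $\ZZ^\ell$-graded right $Q$-modules does not depend on the $q_{ab}$; this is a special case of \cite{Zh}. Indeed, rescale the action of $u_a$ on elements of multidegree $\alpha$ by $\prod_{b>a}\theta_{ab}^{\alpha_b}$. This replaces $q_{ab}$ by $\theta_{ab}q_{ab}$, does not change the underlying graded spaces and maps, and takes free modules to free modules.

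Suppose now that all $q_{ab}$ equal $q$. Let $W$ have basis $u_1,\dots,u_\ell$, and define $T$ on $W\otimes W$ by
\[
T(u_a\otimes u_b)=\begin{cases}
u_b\otimes u_a& a<b,\\
q\,u_b\otimes u_a+(q-1)u_a\otimes u_b& a>b,\\
q\,u_a\otimes u_a& a=b\notin I,\\
-u_a\otimes u_a& a=b\in I.
\end{cases}
\]
This is the standard Hecke symmetry of a superspace (see \cite{Gu} for the general theory). Letting $T_i$ act as $T$ on factors $i$ and $i+1$ makes $W^{\otimes m}$ a right $\cH_m$-module. In fact, each multigraded piece is induced from a one-dimensional module over a parabolic subalgebra, and the formulas above give the action on its usual basis.

The functor $\bS(X)=W^{\otimes m}\otimes_{\cH_m}X$ is exact. It takes values in $\ZZ_{\ge0}^\ell$-graded vector spaces, and $\bS(X\circ Y)=\bS(X)\otimes\bS(Y)$. Since $q\ne-1$, the image of $T-q$ is the span of the relations of $Q$. Thus $\bS(\one_m)=Q_m$, and the natural surjection $\one_a\circ\one_b\to\one_{a+b}$ induces the multiplication of $Q$. Put $\bS_\lambda=\bS(V_\lambda)$.

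For a space $X$ graded by weight, let $\dim_zX=\sum_w z^w\dim X^{(w)}$. By \eqref{eq:pieri}, the polynomials $\dim_z\bS_\lambda$ satisfy the Pieri rule. As the Kostka matrix is invertible, $\dim_z\bS_\lambda$ is the image of the Schur function $s_\lambda$ under the specialization $h_m\mapsto\dim_zQ_m$.

We need two cases. For $A_c=\Bbbk[x_1,\dots,x_c,y]/(y^2)$, with $y$ as the last variable, the generating function of the $\dim_zQ_m$ is $(1+zt)/(1-t)^c$. By \cite[I.5]{Mac},
\begin{equation}\label{eq:hook}
\dim_z\bS_\lambda=\sum_{\lambda/\mu\text{ a vertical strip}}z^{|\lambda/\mu|}s_\mu(1^c).
\end{equation}
The second case is the Koszul dual $B$ of $A_n$. It has pairwise anticommuting generators $\xi_1,\dots,\xi_n,\eta$ with $\xi_a^2=0$, and $\eta$ is the last variable. Its Hilbert series is $(1+t)^n/(1-t)$, and the same expansion gives $\dim\bS_\lambda\ge s_{\lambda'}(1^n)$, where $\lambda'$ is the transpose of $\lambda$. So for $B$ we have $\bS_\lambda\ne0$ whenever $\lambda_1\le n$.
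\end{discussion}

\section{Pure resolutions}

A \define{ladder} is a sequence of integers $\delta_0<\delta_1<\cdots$ such that $\delta_i=i+g$ for $i\gg0$, for some $g=g(\delta)$. The number of integers greater than $\delta_i$ that are missing from $\delta$ is $g_i=g+i-\delta_i$. Following \cite{EFW}, we attach to $\delta$ the partitions
\[
\lambda(i)=(g_0+1,\dots,g_{i-1}+1,g_{i+1},g_{i+2},\dots),\qquad i\ge0.
\]
For $i\geq 1$, the partition $\lambda(i)$ is obtained from $\lambda(i-1)$ by adding $\delta_i-\delta_{i-1}$ boxes to row $i$.

Let $s_\lambda^{(c)}$ be the value of \eqref{eq:hook} at $z=e-1$. Equivalently, it is the Jacobi--Trudi determinant $\det(h_{\lambda_a-a+b})_{a,b}$ with $\sum h_mt^m=(1+(e-1)t)/(1-t)^c$. It is positive if $\lambda_{c+1}\le1$, and zero otherwise.

\begin{definition}\label{def:type}
A \define{type} of \define{codimension} $c$ is a tuple $\bd=(d_0,\dots,d_c;\eps)$, where $0\le c\le n$, the $d_i$ are strictly increasing integers, and $\eps\in\{0,1\}$. Its ladder $\delta=\delta(\bd)$ is
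\[
\delta_i=d_i\quad(i\le c),\qquad \delta_i=d_c+(i-c)+1-\eps\quad(i>c).
\]
The \define{pure table} $\pi(\bd)\in\VV$ has entry $\pi_i=s^{(c)}_{\lambda(i)}$ in position $(i,\delta_i)$, and zeros elsewhere.
\end{definition}

The part $\lambda(i)_{c+1}$ is $0$ for $i\le c$, and is $2-\eps$ for $i>c$. Hence $\pi_0,\dots,\pi_c$ are positive, and $\pi_i=0$ for $i>c$ if $\eps=0$. If $\eps=1$, then $\lambda(c+k)$ is $\lambda(c)$ followed by $k$ parts equal to $1$, so \eqref{eq:hook} gives $\pi_{c+k}=(e-1)^k\pi_c$. In that case the degree sequence is $(d_0,\dots,d_c,d_c+1,d_c+2,\dots)$. Note that $\pi(\bd)$ depends only on $\bd$ and $e$.

\begin{proposition}\label{prop:pure}
For every type $\bd$ of codimension $c$, there is a Cohen--Macaulay $R$-module $M$ of codimension $c$ whose Betti table is a positive multiple of $\pi(\bd)$. If $c=n$, then $M_j=0$ for $j>g(\delta(\bd))$.
\end{proposition}

We first construct resolutions over the algebras of Discussion~\ref{disc:schur}, and then move them to $R$. Let $\mu/\lambda$ be a horizontal strip with $a$ boxes, and choose an inclusion $\iota\colon V_\mu\to V_\lambda\circ\one_a$. For $b\ge0$ it induces
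\[
\varphi_b\colon V_\mu\circ\one_b\longrightarrow V_\lambda\circ\one_a\circ\one_b\longrightarrow V_\lambda\circ\one_{a+b}.
\]
The next lemma is the Hecke algebra version of Olver's nonvanishing of compositions of Pieri maps, which is used for the same purpose in \cite{SW}.

\begin{lemma}\label{lem:olver}
The map $\varphi_b$ is nonzero on every $V_\nu$ that occurs in both its source and its target.
\end{lemma}

\begin{proof}
Let $\psi\colon V_\lambda\circ\one_{a+b}\to V_\nu$ be nonzero. It suffices to show that $\psi\varphi_b\neq0$. The restriction of $\psi$ to $V_\lambda$ has the form \eqref{eq:cu}. Let $\psi'\colon V_\lambda\circ\one_a\to V_\nu$ be its $\cH_{|\mu|}$-linear extension, so that the restriction of $\psi\varphi_b$ to $V_\mu$ is $\psi'\iota$.

Fix a standard filling $\mathsf w$ of $\nu/\mu$ by $|\mu|+1,\dots,|\nu|$. Let $p\colon V_\nu\to V_\mu$ send $v_{\mathsf t\cup\mathsf w}$ to $v_{\mathsf t}$, and the other basis vectors to zero. This map is $\cH_{|\mu|}$-linear, and $p\psi'$ is nonzero on $V_\lambda$ by \eqref{eq:allnonzero}. Since $V_\mu$ occurs only once in $V_\lambda\circ\one_a$, it follows that $p\psi'\iota\ne0$.
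\end{proof}

\begin{lemma}\label{lem:efw}
Let $Q$ be as in Discussion~\ref{disc:schur}, with arbitrary $q_{ab}$, and let $\delta$ be a ladder. There is a right $Q$-module $L$, graded by degree and weight and with nonnegative weights, such that
\begin{enumerate}
\item the $i$th term of the minimal free resolution of $L$ is $\bS_{\lambda(i)}\otimes Q$, where the generators keep their weights and are placed in degree $\delta_i$;
\item $L_j=0$ unless $\delta_0\le j\le g(\delta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We will construct a $\ZZ^\ell$-graded resolution and then shift the total degree, so we may assume that all $q_{ab}$ equal $q$. Put $P_i=\bigoplus_{b\ge0}V_{\lambda(i)}\circ\one_b$. By \eqref{eq:pieri}, $P_i$ is multiplicity free, and $V_\nu$ occurs in it exactly when
\[
\nu_1\ge\lambda(i)_1\ge\nu_2\ge\lambda(i)_2\ge\cdots.
\]
The maps $\varphi_b$ give maps $P_i\to P_{i-1}$. Suppose that $V_\nu$ occurs in $P_i$. Passing to $\lambda(i+1)$ raises row $i+1$ to $g_i+1$, so $V_\nu$ occurs in $P_{i+1}$ if and only if $\nu_{i+1}\ge g_i+1$. For $i\ge1$, passing to $\lambda(i-1)$ lowers row $i$ to $g_i$, so $V_\nu$ occurs in $P_{i-1}$ if and only if $\nu_{i+1}\le g_i$. Thus for $i\ge1$ each constituent of $P_i$ occurs in exactly one of $P_{i+1}$ and $P_{i-1}$. Together with Lemma~\ref{lem:olver}, this shows that $P_\bullet$ is a complex and that it is exact in positive homological degrees.

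The constituents of $\homology_0(P_\bullet)$ satisfy $\nu_{k+1}\le g_k$ for all $k\ge0$, and hence $|\lambda(0)|\le|\nu|\le|\lambda(0)|+g_0$. Applying $\bS$ gives a free resolution over $Q$ with terms $\bS_{\lambda(i)}\otimes Q$. Shift degrees by $\delta_0-|\lambda(0)|$. Then (a) holds, the resolution being minimal because $\delta$ is strictly increasing, and (b) holds because $\delta_0+g_0=g(\delta)$.
\end{proof}

Let $A=A_n$, and let $\mathcal A$ be the abelian category of $A$-modules that are graded by degree and weight and have nonnegative weights.

\begin{lemma}\label{lem:transfer}
There are an integer $b>0$ and an exact functor $\bT$ from $\mathcal A$ to $R$-modules with the following properties.
\begin{enumerate}
\item $\bT$ takes the free module on a generator of degree $j$ and weight $w$ to $R(-j)^{b(e-1)^w}$.
\item $\bT(L)_j\ne0$ if and only if $L_j\neq0$.
\item $\bT$ takes multiplication by $x_i$ to multiplication by $x_i$.
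\end{enumerate}
\end{lemma}

\begin{proof}
Let $(E_\bullet,\partial)$ be the minimal resolution of $\Bbbk$ over $R$, so that $E_k=R(-k)^{b_k}$. Put $b=b_{n+1}$. Then $b>0$ because $R$ is not regular, and $b_{n+1+w}=b(e-1)^w$ for $w\ge0$ by Lemma~\ref{lem:tail}. Let $\EE=\bigoplus_kE_k(k)$, with the $k$th summand in weight $-k$. The map $\partial$ is $R$-linear, has square zero, and raises both degree and weight on $\EE$ by one. So $\EE$ is a bigraded $A$-module, not finitely generated, on which $x_i$ acts through $R$ and $y$ acts as $\partial$. This action commutes with that of $R$. Define
\[
\bT(L)=\text{the weight $-(n+1)$ part of }\EE\otimes_AL.
\]
Properties (a) and (c) are immediate.

Let $\Bbbk_w$ be the residue field of $A$, placed in degree $0$ and weight $w\ge0$. It is resolved by the tensor product of the Koszul complex on $x_1,\dots,x_n$ with the periodic resolution over $\Bbbk[y]/(y^2)$. Since $x_1,\dots,x_n$ is a regular sequence on $\EE$, the weight $-(n+1)$ part of $\Tor^A_\bullet(\EE,\Bbbk_w)$ is, up to twists of the terms, the homology of
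\[
\cdots\to\overline E_{n+3+w}\to\overline E_{n+2+w}\to\overline E_{n+1+w}\to0,\qquad\text{where }\overline E=E\otimes_R\overline R.
\]
Now $\homology_k(\overline E)=\Tor_k^R(\Bbbk,\overline R)=0$ for $k>n$. So the higher Tor groups vanish in this weight. Moreover, $\frakm\overline E_{n+1+w}$ consists of cycles of $\overline E$, because $\frakm^2\overline R=0$, and so it equals the module of boundaries. Therefore $\bT(\Bbbk_w)=\Bbbk^{b(e-1)^w}$, in degree $0$.

For $L\in\mathcal A$ and $j\in\ZZ$, the module $L/L_{>j}$ has a finite filtration by degree shifts of the $\Bbbk_w$ with $w\ge0$. On the other hand, $\Tor^A_\bullet(\EE,L_{>j})$ lives in degrees greater than $j$. It follows that $\Tor_1^A(\EE,L)$ vanishes in weight $-(n+1)$, so $\bT$ is exact. The same filtration gives (b).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:pure}]
Let $L$ be the $A_c$-module given by Lemma~\ref{lem:efw} for $\delta(\bd)$, and put $M=\bT(L\otimes_{A_c}A)$. Extending the resolution of $L$ to $A$ and applying $\bT$ gives a free resolution of $M$. By \eqref{eq:hook} and Lemma~\ref{lem:transfer}(a), its $i$th term is $R(-\delta_i)^{b\pi_i}$. In particular it is minimal, and $\beta(M)=b\,\pi(\bd)$.

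The sequence $x_{c+1},\dots,x_n$ is regular on $L\otimes_{A_c}A$, with quotient $L$. By exactness of $\bT$ it is regular on $M$, with quotient $\bT(L)$. This quotient has finite length and vanishes in degrees greater than $g(\delta(\bd))$. Both assertions follow.
\end{proof}

If $\eps=0$, then $\sum_i(-1)^i\pi_it^{d_i}$ is a multiple of $H_M(t)/H_R(t)$, so it is divisible by $(1-t)^c$. This gives the Herzog--K\"uhl equations, which we will need below:
\begin{equation}\label{eq:HK}
\sum_{i=0}^c(-1)^i\pi_if(d_i)=0\quad\text{for every polynomial $f$ of degree less than $c$}.
\end{equation}

\section{Main result}

Let $\cD$ be the set of types that have $\eps=0$ or $c=n$. For $\bd\in\cD$ put
\[
v(\bd)=(d_0,\dots,d_{c-1},d_c-\tfrac{\eps}{2},\infty,\dots,\infty),
\]
a vector with entries $v_0(\bd),\dots,v_n(\bd)$. We order $\cD$ by comparing these vectors termwise. The table $\pi(\bd)$ lies in $\WW$, and the support of its reduced table consists of the positions $(i,v_i(\bd))$ with $v_i(\bd)<\infty$.

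\begin{theorem}\label{thm:main}
Let $R$ be a standard graded Cohen--Macaulay algebra of minimal multiplicity $e\ge2$ and dimension $n$ over any field.
\begin{enumerate}
\item Every nonzero element of $\BB(R)$ can be written in exactly one way as $\sum_{k=1}^l a_k\pi(\bd^k)$, with $a_k\in\QQ_{>0}$ and $\bd^1<\dots<\bd^l$ in $\cD$.
\item The extremal rays of $\BB(R)$ are exactly the rays spanned by the $\pi(\bd)$ with $\bd\in\cD$. Each of them contains the Betti table of a Cohen--Macaulay module with a pure resolution.
\item $\BB(R)$ is the set of $\beta\in\WW$ such that $\bar\beta\ge0$ and $\Phi_{\bd,\tau}(\beta)\ge0$ for all the functionals of Notation~\ref{not:phi}.
\end{enumerate}
In particular, $\BB(R)$ depends only on $n$ and $e$.
\end{theorem}

We first show that the inequalities in (c) hold for modules. We then show that they force the greedy algorithm of \cite{BS1,ES} to succeed.

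\begin{notation}\label{not:phi}
A pair $(\bd,\tau)$ is \define{admissible} if $\bd=(d_0,\dots,d_n;\eps)$ is a type of codimension $n$, $0\le\tau\le n-1$, and $d_{\tau+1}=d_\tau+1$. For such a pair, put $\delta=\delta(\bd)$ and $g=g(\delta)=d_n-n+1-\eps$, and let
\[
Z=\{\delta_i: i\ge0,\ i\ne\tau,\tau+1\}=\{z_1<z_2<\cdots\}.
\]
Thus $z_1,\dots,z_{n-1}$ are the $d_i$ with $i\neq\tau,\tau+1$. For $j\in\ZZ$, set $z_0=j$ and define
\[
\gamma(j)=\det\bigl(h(g+1+p-z_k)\bigr)_{0\le k,p\le n-1},
\]
where $h$ is the Hilbert function of $R$. For $\beta\in\WW$, define
\[
\Phi_{\bd,\tau}(\beta)=\sum_{i\ge0}\ \sum_{j\le\delta_i}(-1)^i\beta_{i,j}\,\gamma(j).
\]
The sum is finite, because $\gamma(j)=0$ for $j>g+n$. Finally, let $p(j)$ be the number of elements of $Z$ that are less than $j$.
\end{notation}

\begin{lemma}\label{lem:G}
For every admissible pair there is a complex of $R$-modules $G^0\to\dots\to G^{n-1}$, with $G^p=R(g+1+p)^{r_p}$ for some $r_p\ge0$, such that
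\begin{enumerate}
\item $\homology^p(G)_{-j}\neq0$ if and only if $j\notin Z$ and $p=p(j)$;
\item for some $\kappa>0$, we have $\sum_p(-1)^p\dim\homology^p(G)_{-j}=\kappa\gamma(j)$ for all $j$.
\end{enumerate}
In particular, $\gamma(j)=0$ for $j\in Z$, and $(-1)^{p(j)}\gamma(j)>0$ for $j\notin Z$.
\end{lemma}

\begin{proof}
List the set $\{-j: j\in\ZZ\setminus Z\}$ as $t_0<t_1<\cdots$. We have $z_k=k+g+1$ for $k\gg0$. So for $j\ll0$, exactly $g+1-j$ integers greater than $j$ lie outside $Z$. Hence $t$ is a ladder with $g(t)=-g-1$. The number of integers greater than $t_i$ that are missing from $t$ is
\begin{equation}\label{eq:gaps}
g(t)+i-t_i=p(-t_i).
\end{equation}
This number is at most $n-1$, because $Z$ contains every integer from $\delta_{n+1}$ on and has only $n-1$ smaller elements.

Let $P$ be the $B$-module given by Lemma~\ref{lem:efw} for the ladder $t$. By the bound just proved, $P$ lives in degrees $-g-n,\dots,-g-1$, and all the partitions attached to $t$ have first part at most $n$. The corresponding Schur modules are therefore nonzero. So for every $i\geq 0$, the space $\Tor_i^B(P,\Bbbk)$ is nonzero and lives in degree $t_i$.

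The algebras $A$ and $B$ are Koszul and dual to each other, so this Tor is computed by the Koszul complex $P\otimes A^*$ \cite[Chapter~2]{PP}. Its graded dual is the complex of free $A$-modules $P^*\otimes A$, with differential $\sum_a\xi_a^*\otimes x_a+\eta^*\otimes y$. The cohomology of this complex at $P_m^*\otimes A_i$ is dual to $\Tor_i^B(P,\Bbbk)_{m+i}$. Give each bigraded piece of $P^*$ the degree and weight of the piece of $P$ to which it is dual. Then the differential preserves degree and weight, and we obtain a complex $G_A$ in $\mathcal A$ with
\[
G_A^p=P^*_{-g-1-p}\otimes A,\qquad 0\le p\le n-1.
\]
The space $\homology^p(G_A)_{-j}$ is nonzero exactly when there is an $i$ with $-j=t_i$ and $i=t_i+g+1+p$. By \eqref{eq:gaps}, this says that $j\notin Z$ and $p=p(j)$. So $G=\bT(G_A)$ satisfies (a), by Lemma~\ref{lem:transfer}.

The Euler characteristic in (b) equals $\sum_p(-1)^pr_p\,h(g+1+p-j)$. It vanishes for $j=z_1,\dots,z_{n-1}$, which gives $n-1$ linear equations on the vector $((-1)^pr_p)_p$. The minor of this system on the columns $p=1,\dots,n-1$ is $s^{(n)}_\alpha$, where $\alpha_k=g+1+k-z_k$. Here $\alpha$ is a partition with at most $n-1$ parts, so the minor is positive. By Cramer's rule, (b) holds with $\kappa=r_0/s_\alpha^{(n)}$. Finally, $r_0>0$ because $\homology^0(G)\neq0$.
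\end{proof}

\begin{lemma}\label{lem:positive}
Let $(\bd,\tau)$ be admissible.
\begin{enumerate}
\item $\Phi_{\bd,\tau}(\beta(M))\ge0$ for every $R$-module $M$.
\item $\Phi_{\bd,\tau}(\pi(\bd'))=0$ for every $\bd'\in\cD$ with $\bd'\le\bd$.
\item If $\eps=0$, there is a $\kappa'>0$ such that $\gamma(j)=\kappa'\prod_{i\le n,\ i\ne\tau,\tau+1}(d_i-j)$ for all $j\le d_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $F_\bullet$ be the minimal resolution of $M$, and let $G$ be as in Lemma~\ref{lem:G}. Let $C$ be the part of the total complex of $F\otimes_RG$ in internal degree $0$, with $F_i\otimes G^p$ in homological degree $\sigma=i-p$. It is finite-dimensional. Since $G$ is a bounded complex of free modules, $C$ is quasi-isomorphic to $(M\otimes G)_0$. Thus $\homology_\sigma(C)=0$ for $\sigma\ge1$.

Filter $C$ by the degree $j$ of the generators of $F$. The differential of $F$ strictly lowers $j$, by minimality. So the first page of the spectral sequence has
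\[
\dim E^1_{\sigma,j}=\sum_{i-p=\sigma}\beta_{i,j}(M)\dim\homology^p(G)_{-j},
\]
and all differentials from this page on go from a position $(\sigma,j)$ to a position $(\sigma-1,j')$ with $j'<j$. Define
\[
\omega(\sigma,j)=\begin{cases}
(-1)^\sigma&\text{if $\sigma\ge2$, or $\sigma=1$ and $j\le d_\tau+1$, or $\sigma=0$ and $j\le d_\tau$},\\
0&\text{otherwise}.
\end{cases}
\]
Let $j\notin Z$. The number of terms of $\delta$ that are less than $j$ is $p(j)$, $p(j)+1$ or $p(j)+2$, according as $j\le d_\tau$, $j=d_\tau+1$ or $j>d_\tau+1$. The inequality $j\le\delta_i$ holds exactly when $i$ is at least this number, that is, exactly when $\omega(i-p(j),j)\neq0$. By Lemma~\ref{lem:G},
\[
\kappa\,\Phi_{\bd,\tau}(\beta(M))=\sum_{\sigma,j}\omega(\sigma,j)\dim E^1_{\sigma,j}.
\]

We claim that $\omega(\sigma,j)+\omega(\sigma-1,j')\ge0$ whenever $j'<j$. This is clear for $\sigma\ne1$. For $\sigma=1$, if $\omega(1,j)=-1$, then $j'\le d_\tau$ and $\omega(0,j')=1$. By the claim, the weighted sum of dimensions cannot increase from one page to the next. On the last page it is nonnegative, since only terms with $\sigma\le0$ survive. This proves (a).

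(b) The type $\bd'$ has codimension $n$, and $\delta(\bd')\le\delta(\bd)$ termwise. Let $M$ be the module of Proposition~\ref{prop:pure} for $\bd'$. All nonzero entries of $\beta(M)$ lie in the range $j\le\delta_i$. So $\kappa\Phi_{\bd,\tau}(\beta(M))$ is the Euler characteristic of $C$, and hence of $(M\otimes G)_0$. The terms of the latter complex are sums of copies of the $M_{g+1+p}$. These vanish, because $g(\delta(\bd'))\le g$.

(c) For $m\ge2-n$, the function $h(m)$ agrees with a polynomial of degree $n-1$. Since $g+1=d_n-n+2$, the function $\gamma(j)$ agrees for $j\le d_n$ with a polynomial of degree at most $n-1$. It vanishes at $z_1,\dots,z_{n-1}$ and is positive for $j\ll0$.
\end{proof}

The passage to a limit in the next proof is adapted from \cite{BS2}.

\begin{lemma}\label{lem:greedy}
Suppose that $\beta\in\WW$ satisfies $\bar\beta\ge0$, and that $\Phi_{\bd,\tau}(\beta)\ge0$ for all admissible pairs. Then $\beta$ is a nonnegative rational combination of the pure tables of a finite chain in $\cD$.
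\end{lemma}

\begin{proof}
For $\beta'\in\WW$ with $\bar\beta'\ge0$, let $m(\beta')=(m_0,\dots,m_n)$, where $m_i$ is the least $j$ with $\bar\beta'_{i,j}\ne0$, or $\infty$ if there is none. Start with $\beta'=\beta$. As long as $m(\beta')=v(\bd)$ for some $\bd\in\cD$, subtract from $\beta'$ the largest multiple of $\pi(\bd)$ that keeps the reduced table nonnegative. Each step shrinks the finite support of $\bar\beta'$ and strictly increases $m(\beta')$. So the process stops, with
\[
\beta=\sum_{k=1}^la_k\pi(\bd^k)+\beta',\qquad \bd^1<\dots<\bd^l,\qquad v(\bd^k)\le m:=m(\beta').
\]
We assume that $\beta'\ne0$, and find an admissible pair whose functional is negative on $\beta$.

Since $m\notin v(\cD)$, there is a $\tau$ with $m_{\tau+1}<\infty$ and $m_\tau\ge m_{\tau+1}$. Take the largest one. Then there is a $c\ge\tau+1$ such that $m_{\tau+1}<\dots<m_c<\infty$ and $m_i=\infty$ for $i>c$. Put
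\[
d_i=\lceil m_i\rceil\quad(\tau<i\le c),\qquad d_i=\min(m_i,d_{i+1}-1)\quad(i=\tau,\tau-1,\dots,0).
\]
These integers are strictly increasing in $i$, and $d_\tau=d_{\tau+1}-1<m_\tau$. If $c=n$, choose $\eps$ so that $d_n-\eps/2=m_n$. If $c<n$, take $\eps=0$ and $d_i=N+i$ for $c<i\le n$, where $N$ is a large integer. In either case $\bd=(d_0,\dots,d_n;\eps)$ and $\tau$ form an admissible pair; write $\delta=\delta(\bd)$ and $\Phi=\Phi_{\bd,\tau}$. The finite entries of $v(\bd^k)$ are strictly increasing, so descending induction on $i$ gives
\begin{equation}\label{eq:below}
v_i(\bd^k)\le v_i(\bd)\quad\text{for all $i\le c$ and all $k$}.
\end{equation}

Next, $\beta'_{i,j}=0$ whenever $j<\delta_i$. For $i\le c$ this follows from the choice of $d_i$. If $c<n$, the columns of $\beta'$ after the $c$th are zero. If $c=n$ and $i>n$, it follows from \eqref{eq:unreduce} and the choice of $\eps$. We also have $\beta'_{\tau,d_\tau}=0$, and $\gamma(\delta_i)=0$ for $i\ne\tau,\tau+1$. Since $p(d_{\tau+1})=\tau$, Lemma~\ref{lem:G} gives
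\begin{equation}\label{eq:negative}
\Phi(\beta')=(-1)^{\tau+1}\beta'_{\tau+1,d_{\tau+1}}\gamma(d_{\tau+1})=-\beta'_{\tau+1,d_{\tau+1}}|\gamma(d_{\tau+1})|<0.
\end{equation}
If $c=n$, then $\bd^k\le\bd$ for all $k$ by \eqref{eq:below}. So $\Phi(\beta)=\Phi(\beta')<0$ by Lemma~\ref{lem:positive}(b), a contradiction.

Suppose that $c<n$. By Lemma~\ref{lem:positive}(c), we may rescale $\gamma$ and $\Phi$ by a positive constant so that, for $j\le N+n$,
\[
\gamma(j)=f(j)\prod_{c<i\le n}\Bigl(1-\frac{j}{N+i}\Bigr),\qquad\text{where } f(j)=\prod_{i\le c,\ i\neq\tau,\tau+1}(d_i-j).
\]
The polynomial $f$ has degree $c-1$ and does not depend on $N$. Let $N\to\infty$. By \eqref{eq:negative}, $\Phi(\beta')$ tends to $-\beta'_{\tau+1,d_{\tau+1}}|f(d_{\tau+1})|<0$. By \eqref{eq:below}, each $\bd^k$ has codimension $c_k\ge c$. If $c_k=n$, then $\bd^k\le\bd$ for large $N$, so $\Phi(\pi(\bd^k))=0$. If $c_k<n$, then $\pi(\bd^k)$ has finite support, and for large $N$ this support lies in the range $j\le\delta_i$. Hence $\Phi(\pi(\bd^k))$ tends to $\sum_i(-1)^i\pi(\bd^k)_{i,d^k_i}f(d_i^k)$, which is zero by \eqref{eq:HK}. So $\Phi(\beta)<0$ for large $N$, again a contradiction.
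\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemmas~\ref{lem:tail} and~\ref{lem:positive}(a), every element of $\BB(R)$ satisfies the conditions in (c). By Lemma~\ref{lem:greedy}, every table satisfying these conditions is a nonnegative combination of pure tables along a chain in $\cD$. By Proposition~\ref{prop:pure}, every such combination lies in $\BB(R)$. This proves (c) and the existence in (a).

For uniqueness, let $\beta=\sum a_k\pi(\bd^k)$ as in (a). Then $m(\beta)=v(\bd^1)$, so $\beta$ determines $\bd^1$. Some position in the support of $\bar\pi(\bd^1)$ lies in the support of no later $\bar\pi(\bd^k)$. So $a_1$ is the largest $a$ with $\bar\beta-a\bar\pi(\bd^1)\ge0$. Now use induction on $l$.

For (b), it remains to show that each $\pi(\bd)$ with $\bd\in\cD$ is extremal. Suppose that it is a positive combination of tables $\pi(\bd')$ with $\bd'\in\cD$. Comparing the supports of the reduced tables shows that the finite part of each $v(\bd')$ is an initial segment of $v(\bd)$. A Betti table determines the Hilbert series linearly, and Hilbert functions are nonnegative. So Proposition~\ref{prop:pure} shows that no $\bd'$ has smaller codimension than $\bd$. Hence $\bd'=\bd$.
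\end{proof}

\begin{corollary}\label{cor:depth}
Let $0\le a\le b\le n$. Consider the cone generated by the Betti tables of the $R$-modules of codimension at least $a$ and depth at least $n-b$. It is generated by its extremal rays, and these are spanned by the tables $\pi(d_0,\dots,d_c;0)$ with $a\le c\le b$ and the tables $\pi(d_0,\dots,d_b;1)$.
\end{corollary}

\begin{proof}
The listed tables lie in this cone by Proposition~\ref{prop:pure}. Let $M$ be a module as in the statement, and choose $n-b$ linear forms that form a regular sequence on both $R$ and $M$. Reducing modulo them does not change $\beta(M)$, and it replaces $R$ by a Cohen--Macaulay ring $R'$ of dimension $b$ and minimal multiplicity $e$. By Theorem~\ref{thm:main} for $R'$, the table $\beta(M)$ is a positive combination of tables $\pi(d_0,\dots,d_c;0)$ with $c\le b$ and tables $\pi(d_0,\dots,d_b;1)$. Comparing Hilbert series shows that only types of codimension at least $a$ occur. The listed tables are extremal in $\BB(R')$, hence also in this subcone.
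\end{proof}

\begin{remark}
The coordinate ring of the rational normal curve of degree $d\ge2$ has $n=2$ and $e=d$. For this ring, the case $a=b=2$ of Corollary~\ref{cor:depth} is \cite[Theorem~4.1]{KS}; our $\eps=0,1$ correspond to $\ell=0,d-1$ there. Theorem~\ref{thm:main} answers the first question of \cite[\S6]{KS} affirmatively: the whole cone is the sum of the cones of Cohen--Macaulay modules. The second question there asks for an interpretation of the defining inequalities. One is provided by the complexes of Lemma~\ref{lem:G}, whose cohomology gives the coefficients of the $\Phi_{\bd,\tau}$.
\end{remark}

We finish this section by showing that minimal multiplicity is the right hypothesis. We use \cite[Theorem~3.2]{AJK}: if a standard graded algebra has embedding dimension at least two and its residue field has a pure resolution, then that resolution is linear. (It is stated there over infinite fields, and follows in general by extending scalars.)

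\begin{theorem}\label{thm:converse}
For a standard graded algebra $R$ over any field, the following are equivalent.
\begin{enumerate}
\item $\BB(R)$ is generated by the Betti tables of a family of Cohen--Macaulay modules with pure resolutions, no two of which have the same degree sequence.
\item $R$ is a polynomial ring, or $R\cong\Bbbk[x]/(x^m)$, or $R$ is Cohen--Macaulay of minimal multiplicity.
\end{enumerate}
\end{theorem}

\begin{proof}
Assume (b). For polynomial rings, (a) is proved in \cite{ES,BS2}, and for rings of minimal multiplicity it follows from Theorem~\ref{thm:main}. Over $\Bbbk[x]/(x^m)$, every module is a sum of twists of $R$ and of the modules $R/(x^a)$ with $0<a<m$. The latter have degree sequences $(0,a,m,m+a,\dots)$.

Assume (a). We may suppose that $R$ is not a polynomial ring and that $\dim_\Bbbk R_1\ge2$. Writing $\beta(R)$ in terms of the family shows that the family contains a free module. So $R$ is Cohen--Macaulay.

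Now write $\beta(\Bbbk)$ in terms of the family. Each module $M$ that occurs is generated in degree $0$. It satisfies $\beta_{1,1}(M)\le\beta_{0,0}(M)\dim_\Bbbk R_1$, with equality only if $\frakm M=0$. Equality holds for $\Bbbk$, so it holds for each such $M$. Thus the family contains a direct sum of copies of $\Bbbk$. In particular $\Bbbk$ has a pure resolution, which is infinite, and is linear by the result just quoted.

Let $b_i=\beta_{i,i}(\Bbbk)$. The module $\frakm(1)$ has a linear resolution with Betti numbers $b_{i+1}$. Each member of the family that occurs in a decomposition of its table has either a finite resolution or degree sequence $(0,1,2,\dots)$. In the second case it is the sum of copies of $\Bbbk$ found above. So there is a constant $a$ with $b_{i+1}=ab_i$ for $i\gg0$, and $u(t)=(1+at)\sum_ib_i(-t)^i$ is a polynomial. Write $H_R(t)=f(t)/(1-t)^{n}$ with $f(1)\neq0$. From $H_R(t)\sum_i b_i(-t)^i=1$ we get $f(t)u(t)=(1+at)(1-t)^n$. Hence $f$ has degree at most one, and $R$ has minimal multiplicity.
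\end{proof}

\section{An example}\label{sec:example}

Let $R$ be the second Veronese subring of $\Bbbk[x,y,z]$. Then $n=3$ and $e=4$, and the Hilbert function of $R$ begins $1,6,15,28,45$. We display $\beta_{i,j}$ in column $i$ and row $j-i$, starting with row $0$.

The type $(0,1,3,4;1)$ has partitions $(1)$, $(2)$, $(2,2)$, $(2,2,1),\dots$, so its pure table has entries $6,15,57,192,576,\dots$. The type $(0,2,3,4;1)$ has partitions $\emptyset$, $(2)$, $(2,1)$, $(2,1,1),\dots$, and its pure table has entries $1,15,62,192,576,\dots$. This second table is $\beta(R/\frakm^2)$.

Let $J\subset R$ be generated by $x^2$ and the quartics divisible by $x$. The module $M=R/J$ has dimension two and depth zero. To find its Betti table, note that
\[
J/x^2R\cong\bigoplus_{m\ge2}\Bbbk[y,z]_{2m-1}.
\]
This module is generated in degree $2$ and has regularity $2$ over the symmetric algebra of $R_1$. So it has a linear resolution over $R$ by \cite[Theorem~1]{AE}. Its Hilbert series is $t^2(4-2t)/(1-t)^2$, so its Betti numbers are the coefficients of $(4+2t)(1+t)/(1-3t)$. Hence
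\[
\beta(M)=\begin{pmatrix}1&1&\cdot&\cdot&\cdot&\\ \cdot&4&18&56&168&\cdots\end{pmatrix}.
\]
The algorithm of Lemma~\ref{lem:greedy} passes through the chain
\[
(0,1,3,4;1)<(0,2,3,4;1)<(0,2,3;0)<(0,2;0)
\]
and gives
\begin{align*}
\beta(M)={}&\frac1{15}\begin{pmatrix}6&15&\cdot&\cdot&\cdot&\\ \cdot&\cdot&57&192&576&\cdots\end{pmatrix}
+\frac9{40}\begin{pmatrix}1&\cdot&\cdot&\cdot&\cdot&\\ \cdot&15&62&192&576&\cdots\end{pmatrix}\\
&+\frac1{128}\begin{pmatrix}16&\cdot&\cdot\\ \cdot&48&32\end{pmatrix}
+\frac1{16}\begin{pmatrix}4&\cdot\\ \cdot&4\end{pmatrix}.
\end{align*}

For a sample inequality, take $\bd=(0,2,3,4;1)$ and $\tau=1$. Then $\gamma(j)=28h(2-j)-15h(3-j)$. So every $R$-module generated in nonnegative degrees satisfies
\[
57\beta_{1,1}+62\beta_{1,2}-62\beta_{2,2}-15\beta_{2,3}+15\beta_{3,3}\ge0.
\]
The left side vanishes on the first two pure tables above, and it equals $35$ on $\beta(M)$.

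\section{Questions}

\begin{enumerate}
\item[1.] Our results concern Betti tables up to a scalar, and the modules of Proposition~\ref{prop:pure} are in general far from the smallest on their rays. Which multiples of $\pi(\bd)$ are Betti tables of modules? How does the answer vary among rings with the same $n$ and $e$?

\item[2.] Lemma~\ref{lem:efw} also gives pure resolutions over $\Bbbk[x_1,\dots,x_n,y_1,\dots,y_r]/(y_1^2,\dots,y_r^2)$. For $r\ge2$, Theorem~\ref{thm:converse} rules out a description of the cone of the kind given here. Is every Betti table over a complete intersection of quadrics at least an entrywise limit of positive combinations of Betti tables of pure resolutions?
\end{enumerate}

\end{document}
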